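\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mer}{Mer}
\DeclareMathOperator{\rk}{rk}
\begin{document}
\title[Expanders and the congruence subgroup property]{Cayley graph expanders and the congruence subgroup property}
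\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the congruence subgroup property for $\SL_1(D)$ with respect to one split place, where $D$ is any central division algebra of degree at least $3$ over a global function field. This determines all finite quotients of the Cartwright--Steger lattices.

As an application, we identify the finite groups in the expander theorem of Peyerimhoff and Vdovina. We obtain a single tower of Cayley graph expanders of degree $4$, with bounded covering indices, whose groups are $2$-groups with $2$ generators and $4$ relations. None of these groups has a presentation with fewer relations. We also prove the two finite width conjectures of these authors, the second with a corrected normalisation.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Margulis, finite quotients of groups with property (T) have been a standard source of expanders. Particularly explicit examples of such groups were found by Cartwright, Mantero, Steger and Zappa \cite{CMSZ,CS}. They act simply transitively on the vertices of Euclidean buildings, and their congruence quotients give the Ramanujan complexes of \cite{LSV}. Whether they have other finite quotients is a case of Serre's congruence subgroup problem \cite{Se}.

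Peyerimhoff and Vdovina \cite{PV} studied a subgroup of index two in one of these lattices, namely $G=\langle x_0,x_1\mid r_1,r_2,r_3\rangle$ with
\begin{align*}
r_1 &= x_1 x_0 x_1 x_0 x_1 x_0 x_1^{-3} x_0^{-3}, \\
r_2 &= x_1 x_0^{-1} x_1^{-1} x_0^{-3} x_1^2 x_0^{-1} x_1 x_0 x_1,\\
r_3 &= x_1^3 x_0^{-1} x_1 x_0 x_1 x_0^2 x_1^2 x_0 x_1 x_0.
\end{align*}
Put $c_0=x_1$ and $c_{k+1}=[c_k,x_0]$. Their main theorem says that the groups $G_k=\langle x_0,x_1\mid r_1,r_2,r_3,c_k\rangle$ are finite and yield expanders of degree $4$. It comes with a lower bound for $|G_k|$, but no upper bound. They also constructed a second family, a tower of Cayley graphs of $2$-groups, for which no short presentations were given.

We determine the groups $G_k$ and obtain one family with both features. Let $A=\F_2[t,t^{-1},(1+t)^{-1}]$. The group $G$ has an explicit adjoint representation by $9\times9$ matrices over $A$ (see Section \ref{width}). Let $\fa_k\neq0$ be the ideal generated by the entries of $c_k-1$.

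\begin{thm}\label{exp}
Let $k=3j+i\ge2$ with $i\in\{0,1,2\}$.
\begin{enumerate}
\item[(a)] We have $G_k\cong Q_k\times J_k$, where
$$|Q_k|=2^{8j+3},\ 2^{8j+4},\ 2^{8j+7}\qquad\text{for } i=0,1,2,$$
and $J_k$ has a normal subgroup of index $3$ isomorphic to the quotient of $\SL_3(A/\fa_k)$ by the scalar subgroup $\langle c_k\rangle$.
\item[(b)] If $2^m\ge k+4$, there is an odd integer $a$ such that
$$Q_k=\langle\, x_0,x_1\mid r_1,r_2,r_3,\ c_k^{\,a}x_0^{2^m}\,\rangle .$$
Every presentation of $Q_k$ has at least four relations.
\item[(c)] The Cayley graphs of the $Q_k$ with respect to $\{x_0^{\pm1},x_1^{\pm1}\}$ are expanders of degree $4$. They form a tower whose covering indices run periodically through $2,8,16$.
\end{enumerate}
\end{thm}

This is proved in Section \ref{expanders}. In Section \ref{width} we settle Conjectures 1 and 2 of \cite{PV} on finite width, which had been supported by computer calculations. All of this follows from our principal result.

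\begin{thm}\label{csp}
Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $\F_q$. Let $D$ be a central division algebra of degree $d\ge3$ over $F$, let $\cD$ be a maximal $\cO_X$-order in $D$, and let $v$ be a place at which $D$ splits. Then every subgroup of finite index in $\SL_1(\cD(X\setminus v))$ contains a principal congruence subgroup.
\end{thm}

For groups which are isotropic over $F$, Serre's conjecture in higher rank is known by work of many authors, notably Raghunathan; see the survey \cite{PR2}. For $\SL_1(D)$, Prasad and Rapinchuk computed the metaplectic kernel and proved the congruence subgroup property when suitable \emph{infinite} sets of places are inverted \cite{PR1,PR3}; see \cite{Ra} for recent progress in that direction. To our knowledge, the property was not known for any noncommutative $D$ and any finite set of places.

The proof of Theorem \ref{csp} occupies Section \ref{main} and the Appendix. A subgroup of finite index defines a covering of part of the basic locus in a moduli space of shtukas with leg at $v$. Hasse invariants exhibit this locus as an ample complete intersection of dimension $d-1\ge2$, so the covering can be algebraised. We then move the leg to another place $u$, where a projective line joins several conjugates of the subgroup and allows us to compare them.

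The algebraisation step adapts ideas from Grothendieck's Lefschetz theory and from the work of Hartshorne \cite{Ha} and Hironaka--Matsumura \cite{HM} on formal rational functions. The description of the basic locus is an instance of Rapoport--Zink uniformisation (see \cite{AH} for shtukas) and parallels \cite{HTX}. The link between coverings of modular varieties, Hecke correspondences and the congruence subgroup problem goes back to Ihara \cite{Ih}.

\section{The congruence subgroup property}\label{main}

Write $\bG=\SL_1(D)$, $e=d-1$, and $\Fb$ for an algebraic closure of $\F_q$. For a place $u$, let $F_u,\cO_u,\F_u,\pi_u$ be the completion, its integers, its residue field and a uniformiser. Put $q_u=|\F_u|$ and $\pi=\pi_v$. At split places we identify $\cD_u$ with ${\rm M}(d,\cO_u)$.

Let $\widehat\bG$ be the completion of $\bG(F)$ with respect to the finite index subgroups of $\SL_1(\cD(X\setminus v))$. Strong approximation gives an exact sequence
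$$1\to C\to\widehat\bG\to\bG(\mathbb A^v)\to1,$$
where $\mathbb A^v$ denotes the adeles away from $v$. We must show that the profinite group $C$ is trivial. The Margulis--Platonov conjecture is a theorem for $\bG$ (see \cite[3.5]{PR2}), so the following results of Prasad and Rapinchuk apply.

\begin{enumerate}
\item[(PR1)] If $T$ is a finite set of places containing the ramified ones and $U\le\prod_{u\in T}\bG(F_u)$ is compact and open, then $U$ is the profinite completion of $\bG(F)\cap U$ (\cite{PR1}, see also \cite{PR3}).
\item[(PR2)] If $C$ is central in $\widehat\bG$, then $C=1$ (\cite[Theorems 2 and 3]{PR2}).
\end{enumerate}

Let $N$ be a large multiple of a split place other than $v$, and let $\Delta$ be the group of units of $\cD(X\setminus v)$ congruent to $1$ modulo $N$. Their reduced norms are constant, hence equal to $1$. So $\Delta$ is a principal congruence subgroup and a cocompact lattice in $\SL_d(F_v)$. It is torsion free: an element $g\neq1$ of finite order generates a finite field, so $g-1$ is a root of unity and is nonzero modulo $N$.

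Let $\Delta'$ be a normal subgroup of finite index in $\Delta$. Let $C'$ be the intersection of $C$ with the closure of $\Delta'$ in $\widehat\bG$.

\begin{prop}\label{normal}
For almost all places $u$, the preimage of $\bG(F_u)$ in $\widehat\bG$ normalises $C'$.
\end{prop}

We first explain why this is enough.

\begin{proof}[Proof of Theorem \ref{csp}]
Choose a finite set $T\not\ni v$ containing the ramified places, the support of $N$ and the exceptions to Proposition \ref{normal}. Write $\bG(\mathbb A^v)=\bG_T\times\bG^T$. For $U\le\bG_T$ let $E(U)$ be the preimage of $U\times\bG^T$ in $\widehat\bG$. If $U$ is open, then $\bG(F)\cap U$ is dense in $E(U)$.

Let $U$ be the closure of $\Delta$ in $\bG_T$. Then $E(U)$ acts on the finite group $C/C'$. By (PR1) and density, $E(U_1)$ acts trivially for some open $U_1\le U$. As $C\le E(U_1)$, the group $C/C'$ is abelian.

Let $\chi$ be a character of $C/C'$ and let $g\in\widehat\bG$ lie above $\bG_T$. Since $E(1)$ fixes $\chi$, the formula
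$$\psi(h)=\chi(hg^{-1}h^{-1}g)$$
defines a continuous character of $E(1)$ with finite image. Its restriction to $C$ is $h\mapsto\chi(h)\chi(g^{-1}hg)^{-1}$, which is fixed by $E(U_2)$ for $U_2=U_1\cap gU_1g^{-1}$. This restriction determines $\psi$, because $\bG^T$ is topologically perfect. Hence $\ker\psi$ is normal in $E(U_2)$.

The group $E(U_2)/\ker\psi$ is profinite, maps onto $U_2$ with kernel ${\rm im}\,\psi$, and contains $\bG(F)\cap U_2$ as a dense subgroup. By (PR1), $\psi$ is trivial. Thus all of $\widehat\bG$ fixes $\chi$. As $\Delta'$ varies, the characters $\chi$ separate the points of $C$. So $C$ is central, and (PR2) applies.
\end{proof}

It remains to prove Proposition \ref{normal}.

\subsection*{Shtukas}
Let $X^\circ$ be the complement in $X$ of $N$ and the ramified places. Let ${\rm Gr}_\theta$ be the affine Schubert variety for $\theta=(1,0,\dots,0,-1)$. It consists of the lattices $L$ which have the same degree as the standard lattice $L_0$ and satisfy $\dim(L+L_0)/L_0\le1$. It is normal and Cohen--Macaulay of dimension $2e$ \cite{Fa}.

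For a scheme $T$ over $\F_q$ put $\sigma={\rm id}_X\times{\rm Frob}_T$. A \emph{shtuka} with leg $x\colon T\to X^\circ$ will mean the following data:
\begin{itemize}
\item a locally free right $\cD\boxtimes\cO_T$-module $\cE$ of rank one, of the same degree as $\cD$;
\item an isomorphism $\phi\colon\sigma^*\cE\to\cE$ off the graph of $x$, whose relative position along the graph lies in ${\rm Gr}_\theta$ after Morita equivalence;
\item a trivialisation of $(\cE,\phi)$ over $N\times T$.
\end{itemize}
We use the standard foundational theorem on these objects:

\smallskip
\emph{For large $N$, shtukas are represented by a quasi-projective $X^\circ$-scheme $\cS$, which is \'etale locally isomorphic to $X^\circ\times{\rm Gr}_\theta$.}
\smallskip

\noindent See \cite[Proposition 1.11]{La} for finite type. For the other assertions see \cite[Proposition 2.16, Theorem 2.20]{Va} and, for nonsplit groups, \cite{AH,AHb}. The scheme $\cS$ need not be proper over $X^\circ$.

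A \emph{$v$-isogeny} is an isomorphism of the above data over $(X\setminus v)\times T$. Let $\cH$ classify the $v$-isogenies under which $\cE_1(-v)\subset\cE_2\subset\cE_1(v)$. The projections $p_1,p_2\colon\cH\to\cS$ are projective, since the possible $\cE_2$ for given $\cE_1$ form a closed subscheme of a Grassmannian, and symmetrically. Over $X^\circ\setminus v$ they are finite \'etale. Indeed, there $\phi$ is an isomorphism on $\cE_1(v)/\cE_1(-v)$, so this module is \'etale locally constant by Lang's theorem, and $\cE_2$ corresponds to a $\phi$-stable submodule.

Shtukas can be built from lattices. Let $x\in X^\circ(\Fb)$ lie above $u$, and let $\varphi$ be the $q_u$-Frobenius on lattices in $\Fb((\pi_u))^d$. We call $L$ \emph{rational} if $\varphi L=L$; these are the lattices coming from $F_u^d$. Suppose that
\begin{equation}\label{adl}
\deg L=0,\qquad\dim(L+\varphi L)/L\le1.
\end{equation}
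Modify the trivial shtuka $\cD$ at the $\deg u$ points above $u$ by $L,\sigma^*L,\dots,(\sigma^*)^{\deg u-1}L$. The result is a shtuka with leg $x$. This works equally for families of lattices over reduced schemes. If $L$ is rational, the new $\phi$ is an isomorphism everywhere, and the leg may be placed anywhere.

Let $\cB$ be the graph whose vertices are the rational lattices of degree $0$ at $v$, and whose edges are the pairs $\varepsilon=(\Lambda_1,\Lambda_2)$ with $\pi\Lambda_1\subset\Lambda_2\subset\pi^{-1}\Lambda_1$. It is connected, and $\Delta$ acts freely on it with finite quotient. Vertices and edges give sections
$$y_\Lambda\colon X^\circ\to\cS,\qquad y_\varepsilon\colon X^\circ\to\cH,$$
which depend only on their $\Delta$-orbits. Finally, define a line bundle on $\cS$ by
$$\omega=\det\big(\cE(x)/\phi(\sigma^*\cE)\big)\otimes\det\big(\cE(x)/\cE\big)^{-1}.$$

\subsection*{The basic locus}
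Fix $x_v\in X(\Fb)$ above $v$, and let $S$ be the fibre of $\cS$ over $x_v$. Completion at $x_v$ and Morita equivalence attach to a point of $S(\Fb)$ a lattice $L$, together with a semilinear bijection $\varphi$ of $L[1/\pi]$ induced by $\phi^{\deg v}$. The point is \emph{basic} if $\varphi$ fixes some lattice.

Let $\cM$ be the reduced locus \eqref{adl} in the affine Grassmannian at $x_v$, and let $Z$ be its image in $S$. Thus $Z(\Fb)$ is the $v$-isogeny class of the trivial shtuka.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] For $L\in\cM(\Fb)$, the sum $\Lambda=\sum_{n\ge0}\varphi^nL$ is a rational lattice, and $\pi\Lambda\subset L$.
\item[(b)] $Z$ is projective of dimension at most $e$, the bundle $\omega|_Z$ is ample, and $\Delta\backslash\cM\to Z$ is a universal homeomorphism.
\item[(c)] The basic locus is closed in $S$, and $Z$ is open and closed in it.
\end{enumerate}
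\end{lemma}

\begin{proof}
Put $\Sigma_n=L+\dots+\varphi^nL$, so that $\dim\Sigma_{n+1}/\Sigma_n\le1$. As $L$ is defined over a finite field, there is a least $r$ with $\Sigma_r=\Sigma_{r+1}$, and $\Lambda=\Sigma_r$ is rational. For $1\le n<r$, the distinct lattices $\Sigma_n$ and $\varphi\Sigma_n$ contain $\varphi\Sigma_{n-1}$ with codimension one. Hence
$$\Sigma_{n-1}=\Sigma_n\cap\varphi^{-1}\Sigma_n.$$
If $r\ge1$, descending induction shows that $L$ contains $\pi\Lambda$ and is determined by the hyperplane $\Sigma_{r-1}/\pi\Lambda$ of $\Lambda/\pi\Lambda$. This proves (a) and shows that $\dim\cM\le e$.

By (a), $\cM$ is the locally finite union of the projective schemes $\cM_\Lambda=\{L\in\cM:\pi\Lambda\subset L\subset\Lambda\}$ with $\Lambda$ rational. These fall into finitely many $\Delta$-orbits. The action of $\Delta$ is properly discontinuous, and free because $\Delta$ is torsion free. So $\Delta\backslash\cM$ is a proper algebraic space. The self-isogenies of the trivial shtuka are exactly the elements of $\Delta$. Therefore $\Delta\backslash\cM\to S$ is injective on $\Fb$-points, hence finite and radicial. The pullback of $\omega$ to $\cM_\Lambda$ is
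$$\big(\det(\Lambda/\varphi L)\otimes\det(\Lambda/L)^{-1}\big)^d=\det(\Lambda/L)^{d(q_v-1)},$$
which is ample. This gives (b).

At a basic point, $\varphi$ has a fixed basis by Lang's theorem, so it fixes a lattice of the same degree as $L$. The point is therefore $v$-isogenous to one whose $\phi$ is an isomorphism. Such a shtuka descends to $X$, so it is one of the finitely many $\F_v$-rational points of the fibre. The proof of (b) applies with it in place of $\cD$. Thus the basic locus is a finite disjoint union of closed isogeny classes.
\end{proof}

Let $R=\Fb[[s]]$ be the completed local ring of $X_{\Fb}$ at $x_v$, and let $K=R[1/s]$. The scheme $Y=\cS_R$ is normal, excellent and flat over $R$, with special fibre $S$. Let $\widehat Y$ be its formal completion along $Z$. The next proposition is proved in the Appendix. It is the step which requires $d\ge3$.

\begin{prop}\label{count}
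Let $\cF$ be a locally free sheaf of finite rank on $\widehat Y$.
\begin{enumerate}
\item[(a)] For every line bundle $\cL$, we have $\rk_RH^0(\widehat Y,\cF\otimes\cL^n)=O(n^{2e})$.
\item[(b)] If $\cF$ has rank $r>0$ on one connected component of $Z$ and is zero on the others, then $\rk_RH^0(\widehat Y,\cF\otimes\omega^n)\sim\delta rn^{2e}$, where $\delta>0$ depends only on the component.
\end{enumerate}
\end{prop}

\subsection*{Algebraisation}
Let $x$ be a point of $X^\circ\setminus v$ with values in a field. A \emph{model of $\Delta'$ over $x$} consists of a finite morphism $S'\to\cS_x$, an isomorphism $\alpha\colon p_1^*S'\to p_2^*S'$ over $\cH_x$, and rational points $y'_\Lambda\in S'$ above the $y_\Lambda$, such that
\begin{enumerate}
\item[(i)] $S'\to\cS_x$ is \'etale at each $y'_\Lambda$;
\item[(ii)] $y'_{\Lambda_1}=y'_{\Lambda_2}$ if and only if $\Lambda_2\in\Delta'\Lambda_1$;
\item[(iii)] for each edge $\varepsilon=(\Lambda_1,\Lambda_2)$, the fibre of $\alpha$ at $y_\varepsilon$ sends $y'_{\Lambda_1}$ to $y'_{\Lambda_2}$.
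\end{enumerate}

\begin{prop}\label{model}
There is a model of $\Delta'$ over $\Spec K$.
\end{prop}

\begin{proof}
\emph{Step 1: the formal covering.} By Lemma \ref{basic} and topological invariance of \'etale coverings, $\Delta'\backslash\cM$ defines a $\Delta/\Delta'$-torsor $Z'\to Z$. It extends uniquely to a finite \'etale covering $\widehat Y'\to\widehat Y$, given by a sheaf of algebras $\cA$.

The sets $p_1^{-1}Z$ and $p_2^{-1}Z$ coincide. Let $\cM^{(2)}\subset\cM\times\cM$ be defined by $\pi L_1\subset L_2\subset\pi^{-1}L_1$. As in Lemma \ref{basic}, $\Delta\backslash\cM^{(2)}\to p_1^{-1}Z$ is a universal homeomorphism. Both pullbacks of $Z'$ correspond to $\Delta'\backslash\cM^{(2)}$. This gives an isomorphism $\beta\colon p_1^*\cA\cong p_2^*\cA$ on the completion of $\cH_R$ along $p_1^{-1}Z$.

\smallskip
\emph{Step 2: meromorphic sections.} Put
$$B=\Mer(Y,\cA):=\varinjlim_{\cJ}H^0(\widehat Y,\cA\otimes\cJ),$$
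where $\cJ$ runs through the coherent subsheaves of the sheaf of rational functions on $Y$. The transition maps are injective, since completion is flat. Then $B$ is an algebra over the ring $\kappa(Y)$ of rational functions. We claim that it is finite over $\kappa(Y)$.

We may work on one component of $Y$. Let $\cL$ be very ample, and let $b_1,\dots,b_m\in B$ be linearly independent. After multiplication by a common denominator, they are sections of $\cA\otimes\cL^{n_0}$ for some $n_0$. Multiply these by the monomials of degree $n$ in $2e+1$ sections of $\cL$ which are algebraically independent over $K$. We obtain
$$m\binom{n+2e}{2e}\le\rk_RH^0(\widehat Y,\cA\otimes\cL^{n+n_0}).$$
Letting $n\to\infty$, Proposition \ref{count}(a) bounds $m$ independently of the $b_i$. This proves the claim.

Let $z'\in Z'(\Fb)$ lie above $z\in Z$. The completed local ring of $\widehat Y'$ at $z'$ is $\widehat\cO_{Y,z}$, which is a normal domain by excellence. So the rings of connected affine open subsets of $\widehat Y'$ are normal domains. Now $B$ is a product of factors indexed by the components of $Z'$, and expansion at $z'$ embeds the corresponding factor in the fraction field of $\widehat\cO_{Y,z}$. Hence each factor is a field.

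Let $Y'$ be the normalisation of $Y$ in $B$. It is finite over $Y$. Expansion at $z'$ sends integral elements into $\widehat\cO_{Y,z}$, so it defines a $Y$-morphism
$$t_{z'}\colon\Spec\widehat\cO_{Y,z}\to Y'.$$
Let $\eta(z')$ be the image of the closed point. The domain $\widehat\cO_{Y',\eta(z')}$ is finite over $\widehat\cO_{Y,z}$ and retracts onto it. The kernel of the retraction is a prime lying over $0$, so it is zero. Thus $Y'\to Y$ is \'etale at $\eta(z')$.

\smallskip
\emph{Step 3: $\eta$ is injective.} As $\eta$ is equivariant and lies over $Z$, it suffices to show that an element $g\in\Delta/\Delta'$ fixing $\eta(z')$ is trivial. By \'etaleness, $g$ is the identity on the component of $Y'$ through $\eta(z')$. Let $\cA_1$ be the factor of $\cA$ belonging to the component of $z'$. Then $g$ preserves $\cA_1$ and fixes all its meromorphic sections. So
$$H^0(\widehat Y,\cA_1\otimes\omega^n)=H^0(\widehat Y,\cA_1^{\,g}\otimes\omega^n)\quad\text{for all }n.$$
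The sheaf of invariants $\cA_1^{\,g}$ is locally free of rank $\rk\cA_1/{\rm ord}(g)$. Proposition \ref{count}(b) forces $g=1$.

For a vertex $\Lambda$ take $z'=\Delta'\Lambda$. The section $y_\Lambda\colon\Spec R\to Y$ factors through $\Spec\widehat\cO_{Y,z}$, and composition with $t_{z'}$ gives $y'_\Lambda\in Y'(R)$. The generic points of these sections satisfy (i) and (ii) for $S'=Y'_K$.

\smallskip
\emph{Step 4: the isomorphism $\alpha$.} Let $H$ be the reduced closure in $\cH_R$ of a component of $\cH_K$. Each $p_i\colon H\to Y$ is proper and generically finite onto a component of $Y$. For coherent $\cJ$ on $H$, the theorem on formal functions \cite[III, 4.1.5]{EGA} and the projection formula give
$$H^0(\widehat H,p_i^*\cA\otimes\cJ)=H^0(\widehat Y,\cA\otimes p_{i*}\cJ).$$
As $\cJ$ exhausts the rational functions on $H$, the sheaves $p_{i*}\cJ$ exhaust the constant sheaf $\kappa(H)$ on $p_i(H)$. Therefore
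$$\Mer(H,p_i^*\cA)=B\otimes_{\kappa(Y),p_i}\kappa(H).$$
So $\beta$ identifies the generic fibres of $p_1^*Y'_K$ and $p_2^*Y'_K$ over $\cH_K$. Since the $p_i$ are \'etale over $K$, both schemes are the normalisations of $\cH_K$ in these generic fibres. This yields $\alpha$.

To check (iii), choose $H$ containing the section $y_\varepsilon$, and let $O$ be the completed local ring of $H$ at the closed point $h$ of this section. Put $z_i'=\Delta'\Lambda_i$. The morphism $t_{z_i'}$ induces a section $t_i$ of $p_i^*Y'$ over $\Spec O$. Over $O\otimes_{\cO_H}\kappa(H)$ it is given by expansion at the point $(h,z_i')$ of $p_i^*Z'$. These two points correspond under $\beta$, so $\alpha t_1=t_2$ over that ring. By flatness it contains $O[1/s]$, so the equality holds over $O[1/s]$. Restricting to the generic point of $y_\varepsilon$ gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
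As $\Delta'\backslash\cB$ is finite, a model involves only finitely many schemes, morphisms and points. By spreading out \cite[IV, \S8 and 17.7.8]{EGA}, our model is defined over a finitely generated $\F_q$-algebra $R_0\subset K$ with a morphism $\Spec R_0\to X^\circ\setminus v$. After localising $R_0$, conditions (i)--(iii) hold in every fibre. This morphism is dominant, so its image contains almost all places. Hence there is a number $m$ with the following property. For almost all $u$, there is a model $S'$ over some $x\in X^\circ(\Fb)$ above $u$, for which all geometric fibres of $S'\to\cS_x$ have at most $m$ points. Fix such a place with $q_u\ge m$.

Choose rational lattices $L_-\subset\cO_u^d\subset L_+$, both inclusions of codimension one, with $\pi_uL_+\subset L_-$. The lattices $L_z$ strictly between $L_-$ and $L_+$ are parametrised by $z\in\PP^1$ and satisfy \eqref{adl}. Modifying $\cD$ by $\Lambda$ at $v$ and by $L_z$ at $u$ defines a morphism $f_\Lambda\colon\PP^1\to\cS_x$. In the same way, each edge of $\cB$ defines a morphism $\PP^1\to\cH_x$.

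Let $\Delta_u\le\Delta$ be the congruence subgroup which preserves $L_\pm$ and acts trivially on $L_+/L_-$. Then $f_{\gamma\Lambda}=f_\Lambda$ for $\gamma\in\Delta_u$. Fix a vertex $\Lambda_0$ and put $W=f_{\Lambda_0}^*S'$. For $\gamma\in\Delta_u$, choose a path from $\Lambda_0$ to $\gamma\Lambda_0$. Composing the pullbacks of $\alpha$ along its edges gives an automorphism $a_\gamma$ of $W$ over $\PP^1$.

For $z\in\PP^1(\F_u)$, strong approximation provides $g_z\in\bG(F)$ with $g_z\cO_u^d=L_z$, which is integral away from $u,v$ and congruent to $1$ modulo $N$. Multiplication by $g_z$ shows that $f_\Lambda(z)=y_{g_z^{-1}\Lambda}$, and likewise for edges. So $y'_{g_z^{-1}\Lambda_0}$ defines a point $w_z\in W$ above $z$, at which $W\to\PP^1$ is \'etale. By (iii), $a_\gamma$ sends it to the point defined by $y'_{g_z^{-1}\gamma\Lambda_0}$. Since $g_z^{-1}\gamma g_z\in\Delta$ and $\Delta$ acts freely on $\cB$, condition (ii) gives
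\begin{equation}\label{fix}
a_\gamma(w_z)=w_z\iff\gamma\in g_z\Delta'g_z^{-1}.
\end{equation}

At most $m$ irreducible components of $W$ dominate $\PP^1$. So two of the $q_u+1$ points, say $w_z$ and $w_{z'}$, lie on the same component. An automorphism over $\PP^1$ fixing one of them fixes that component pointwise, by \'etaleness. Thus \eqref{fix} yields
$$\Delta_u\cap g_z\Delta'g_z^{-1}=\Delta_u\cap g_{z'}\Delta'g_{z'}^{-1}.$$
Take closures in $\widehat\bG$ and intersect with $C$, which lies in the closure of $\Delta_u$. We find that $g=g_z^{-1}g_{z'}$ normalises $C'$.

The normaliser of $C'$ also contains the closure of $\Delta$, and in particular $C$. So its image in $\bG(\mathbb A^v)$ contains $\SL_d(\cO_u)$ and the $u$-component of $g$. The latter lies outside $\SL_d(\cO_u)$, since $L_z\ne L_{z'}$. As $\SL_d(\cO_u)$ is a maximal subgroup of $\SL_d(F_u)$, the proposition follows.
\end{proof}

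\section{Commutator schemes and finite width}\label{width}

Let $q$ be a power of a prime $p\ne3$, and let $\rho$ generate ${\rm Gal}(\F_{q^3}/\F_q)$. Let $D$ be the skew field of fractions of $\F_{q^3}[\tau]$, where $\tau a=a^\rho\tau$. Its centre is $F=\F_q(t)$ with $t=\tau^3$, and it ramifies exactly at $t=0,\infty$. We take for $v$ the place $t=1$, and for $\cD$ the maximal order extending $\F_{q^3}[\tau]$.

Let $\mu\le\F_{q^3}^\times$ be the group of elements of norm one. The elements $b_a=1-a\tau$, $a\in\mu$, have reduced norm $1-t$. They generate a subgroup $\Gamma_q$ of $D^\times/F^\times$ which acts simply transitively on the vertices of the building of ${\rm PGL}_3(F_v)$. This is the group of \cite[Section 4]{CMSZ}, in the description of \cite{CS,LSV}. By \cite[Section 2]{PV}, $G$ has index two in $\Gamma_2$, and $x_0^{-1},x_1^{-1}$ are two of the $b_a$. The adjoint representation mentioned in the introduction is conjugation on $\F_8[\tau]\otimes_{\F_2[t]}A$.

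We number the lower central series and the lower exponent-$2$ central series from $0$. Thus $\gamma_0=\lambda_0$ is the whole group, $\gamma_{i+1}=[\gamma_i,\gamma_0]$ and $\lambda_{i+1}=[\lambda_i,\lambda_0]\lambda_i^2$. Let $H_i$ be the groups of unitriangular matrices of \cite{PV}. All we need about them is that $\lambda_i(G)\le H_i$ and
\begin{equation}\label{pv}
\log_2[G:G\cap H_i]\ge3i-\lfloor i/3\rfloor-1\qquad(i\ge1),
\end{equation}
see \cite[Corollary 2.4]{PV}.

\begin{thm}\label{fw}
\begin{enumerate}
\item[(a)] For $i\ge1$, the group $\gamma_i(\Gamma_q)/\gamma_{i+1}(\Gamma_q)$ is elementary abelian of order
$$\begin{cases}q^3,&\text{if } i\equiv0,1\bmod3,\\ q^2,&\text{if } i\equiv2\bmod3.\end{cases}$$
\item[(b)] We have $\lambda_i(G)=G\cap H_i$ for $i\ge1$. For $i\ge2$, the groups $\lambda_i(G)/\lambda_{i+1}(G)$ and $\gamma_i(G)/\gamma_{i+1}(G)$ are isomorphic, with the orders in (a) for $q=2$.
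\end{enumerate}
\end{thm}

\begin{rmk}
Part (b) is Conjecture 1 of \cite{PV}, and gives average width $8/3$. Part (a) is Conjecture 2 with $\log_p$ replaced by $\log_q$. It shows that this replacement is necessary whenever $q\neq p$.
\end{rmk}

Let $D_0$ be the completion of $D$ at $t=0$. Put
$$P_n=\{g\in\SL_1(D_0):g\equiv1\bmod\tau^n\},\qquad P=P_1.$$
Let $\ft\subset\F_{q^3}$ be the plane of elements of trace zero. Leading terms identify $V_n=P_n/P_{n+1}$ with $\F_{q^3}\tau^n$ if $3\nmid n$, and with $\ft\tau^n$ if $3\mid n$ \cite{Ri}. Commutators induce the bracket
\begin{equation}\label{br}
[a\tau^n,w\tau]=(aw^{\rho^n}-wa^\rho)\tau^{n+1}.
\end{equation}

\begin{lemma}\label{span}
If $w,w'\in\F_{q^3}$ are linearly independent over $\F_q$, then $[V_n,w\tau]+[V_n,w'\tau]=V_{n+1}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
We have $[a(w\tau)^n,w\tau]=(a-a^\rho)(w\tau)^{n+1}$. Since $p\ne3$, the map $1-\rho$ sends both $\F_{q^3}$ and $\ft$ onto $\ft$. So $[V_n,w\tau]=\ft\,(w\tau)^{n+1}$. If $3\mid n+1$, this is $V_{n+1}$. Otherwise the coefficient of $(w\tau)^{n+1}$ is $w$ or $1/w^{\rho^2}$, up to $\F_q^\times$. Then $w$ and $w'$ give different planes.
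\end{proof}

\begin{prop}\label{completion}
The profinite completion of $\Gamma_q$ is $P\times J$, where $J$ contains
$$J^1=\SL_1(D_\infty)\times\prod_{u\ne0,1,\infty}\SL_3(\cO_u)$$
as a normal subgroup of index $3$. Every finite nilpotent continuous quotient of $J$ has order dividing $9$.
\end{prop}

\begin{proof}
Let $\Gamma^1=\SL_1(\cD(X\setminus v))\cap P$. A word in the $b_a$ with exponent sum $3n$ lies in $\Gamma^1$ after division by $(1-t)^n$. These words act transitively on the vertices of type $0$. The group $\Gamma^1$ acts freely on those vertices, since $P$ is torsion free. So these words exhaust $\Gamma^1$, which is therefore normal of index $3$ in $\Gamma_q$.

By Theorem \ref{csp} and strong approximation, $\widehat{\Gamma^1}=P\times J^1$. Both factors are normal in $\widehat\Gamma_q$. The assignment $b_a\mapsto(1-t)^{-1/3}b_a$ extends the projection onto $P$ to $\widehat\Gamma_q$. We take its kernel for $J$.

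Write $\SL_1(D_\infty)=P'\rtimes\mu$, where $P'$ is the analogue of $P$ at $\infty$. By Lemma \ref{span}, applied with $\rho^{-1}$, the abelianisation of $P'$ is $\F_{q^3}$. Each $a\in\mu\setminus\F_q$ acts on it by a scalar different from $1$. Hence
\begin{equation}\label{inf}
\overline{[a,P']}=P'.
\end{equation}
A nilpotent quotient of $J$ therefore kills $P'$. It also kills the perfect groups $\SL_3(\cO_u)$. The group $J/J^1$ acts on $\mu$ as the Galois group, and $\gcd(q-1,|\mu|)$ divides $3$. So the part of $\mu$ prime to $3$ is killed too. Finally, $9$ does not divide $|\mu|=q^2+q+1$.
\end{proof}

Now let $q=2$. After conjugation by an element of $\F_8^\times$, we may assume that $x_0=(1+\tau)^{-1}$. The leading terms of $x_0,x_1$ span $W\tau$, where $W=\F_2+\F_2\zeta$ for some nonzero $\zeta\in\ft$. Note that $\zeta^{-1}\notin W$, as $\zeta$ has degree $3$. Let $\overline G$ be the preimage of $W\tau$ in $P$. Since $J$ has no open subgroup of index two,
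\begin{equation}\label{Ghat}
\widehat G=\overline G\times J,\qquad\log_2[\overline G:P_{i+1}]=3i-\lfloor i/3\rfloor-1\quad(i\ge1).
\end{equation}
Lemma \ref{span} gives $\overline{[P_n,\overline G]}=P_{n+1}$. Let $M_k$ be the closed normal subgroup of $\overline G$ generated by $c_k$.

\begin{prop}\label{scheme}
For $k\ge1$ we have $P_{k+3}\le M_k\le P_{k+1}$. The index $[M_k:P_{k+3}]$ is $4$ if $3\mid k$, and $8$ otherwise. Moreover, $\overline{[M_1,\overline G]}=P_3$.
\end{prop}

\begin{proof}
For $a\in\ft$ we have $a+a^\rho=a^{\rho^{-1}}$. By \eqref{br} and induction, $c_k$ has leading term $\xi_k=\zeta^{\rho^{-k}}\tau^{k+1}$. We compute $[\xi_k,W\tau]$ from \eqref{br}.

If $k\equiv1\bmod3$, then $[\xi_k,w\tau]$ vanishes only when $\zeta w\in\F_2$. So $[\xi_k,W\tau]$ has dimension two and equals $V_{k+2}$.

If $k\equiv0\bmod3$, then $[\xi_k,\zeta\tau]=0$, so $[\xi_k,W\tau]=\F_2\xi_{k+1}$. By the previous case, its bracket with $W\tau$ is $V_{k+3}$.

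If $k\equiv2\bmod3$, then $[\xi_k,W\tau]=\zeta W\tau^{k+2}$. The bracket of this plane with $\tau$ is $\ft\tau^{k+3}$, because $1\notin\zeta W$. Also $[\zeta^2\tau^{k+2},\zeta\tau]=\tau^{k+3}$. Together these span $V_{k+3}$.

In all cases Lemma \ref{span} gives $P_{k+3}\le M_k$. Modulo $P_{k+3}$, the group $M_k$ is generated by $c_k$ and $[\xi_k,W\tau]$, and $c_k^2\in P_{2k+2}\le P_{k+3}$. This gives the index. The last assertion follows from the first case.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fw}]
The groups $\Gamma_q$ and $G$ have property (T). So their nilpotent quotients are finite and can be computed in the profinite completions. By Proposition \ref{completion}, $J$ contributes only an abelian $3$-group to these quotients. The closed lower central series of $P$ is $\gamma_i(P)=P_{i+1}$, by Lemma \ref{span}. This proves (a).

As $\overline G$ has two generators and $\overline G/P_2\cong\F_2^2$, we have $\lambda_1(\overline G)=P_2$. By induction, $\lambda_i(\overline G)=P_{i+1}$. Thus $G/\lambda_i(G)=\overline G/P_{i+1}$ for $i\ge1$. Comparing \eqref{Ghat} with \eqref{pv} gives $\lambda_i(G)=G\cap H_i$. Finally $\gamma_1(\overline G)=M_1$, so Proposition \ref{scheme} gives $\gamma_i(\overline G)=P_{i+1}$ for $i\ge2$.
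\end{proof}

\section{Construction of the expanders}\label{expanders}

We put $Q_k=\overline G/M_k$. Its order is as stated in Theorem \ref{exp}, by \eqref{Ghat} and Proposition \ref{scheme}.

By Margulis' normal subgroup theorem \cite[Chapter IV]{Ma}, every proper quotient of $G$ is finite. So adding a relator $w\ne1$ to $G$ yields the quotient of $\overline G\times J$ by the closed normal subgroup generated by $w$.

We also use Klingenberg's theorem \cite{Kl}: a normal subgroup of $\SL_3(\cO_u)$ contains the congruence subgroup $\SL_3(\cO_u,\mathfrak b)$, where $\mathfrak b$ is the smallest ideal modulo which it is scalar. For $g\in{\rm GL}_3(\cO_u)$ it implies
\begin{equation}\label{kl}
[g,\SL_3(\cO_u)]=\SL_3(\cO_u,\fa),
\end{equation}
where $\fa$ is the smallest ideal modulo which $g$ is scalar. Indeed, let $\mathfrak b\subset\fa$ be the ideal attached to the left side. Modulo $\mathfrak b$, the map $h\mapsto[g,h]$ is a homomorphism from a perfect group to the scalars. It is therefore trivial, and $\mathfrak b=\fa$.

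\begin{proof}[Proof of Theorem \ref{exp}]
(a) Reduction at $\infty$ maps $\Gamma_2$ to the Frobenius group $\mu\rtimes\mathbb Z/3$ of order $21$, sending $b_a$ to the class of $a\tau$. The images of $x_0,x_1$ are distinct and lie in the same nontrivial coset of $\mu$. So they do not commute, and every $c_k$ with $k\ge1$ has nontrivial image in $\mu$. By \eqref{kl} and the argument for \eqref{inf},
$$J^1/\overline{[c_k,J^1]}=\mu\times\SL_3(A/\fa_k).$$
The components of $c_k$ in $\overline G$, $\mu$ and $\SL_3(A/\fa_k)$ are a pro-$2$ element, an element of order $7$, and a scalar of order dividing $3$. By coprimality, each lies in the closed subgroup generated by $c_k$. This proves (a).

\smallskip
(b) Put $h=x_0^{2^m}=(1+\tau^{2^m})^{-1}$. Modulo a place $u\ne0,1,\infty$, it is a nonscalar unit of the \'etale algebra $\F_u[\tau]/(\tau^3-t)$. So its image in ${\rm PGL}_3(\F_u)$ is nontrivial and has odd order.

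The commutator $[c_k,h]\in D$ is not a scalar. Otherwise it would be a cube root of unity in $\F_2(t)$, hence $1$. As $F(h)=F(\tau)$ contains $x_0$, this would give $c_{k+1}=1$, contrary to Proposition \ref{scheme}. So $c_k$ and $h$ commute in ${\rm PGL}_3(\F_u)$ for only finitely many $u$. Choose an odd $a$ such that $c_k^a$ has $2$-power order in each of these finitely many groups. Then $w=c_k^ah$ is nontrivial in ${\rm PGL}_3(\F_u)$ for every $u\ne0,1,\infty$.

The exponent sum of $w$ is prime to $3$. Hence its $J$-component generates $J/J^1$ and acts nontrivially on $\mu$. By \eqref{inf} and \eqref{kl}, $\overline{[w,J^1]}=J^1$. Coprimality now shows that the closed normal subgroup generated by $w$ contains $J$. In $\overline G$ we have
$$h\in P_{2^m}\le P_{k+4}\le\overline{[M_k,\overline G]}.$$
Since $a$ is odd and $\overline G$ is a pro-$2$ group, $w$ generates $M_k$ as a closed normal subgroup. This proves the presentation.

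For minimality, write $Q_k=\Phi/\mathcal R$, where $\Phi$ is the free pro-$2$ group on $x_0,x_1$. The quotients $\lambda_i/\lambda_{i+1}$ for $i=0,1,2$ have dimensions $2,3,5$ for $\Phi$, and $2,3,2$ for the pro-$2$ completion $\overline G$ of $G$. So $r_1,r_2,r_3$ lie in $\lambda_2(\Phi)$ and are independent modulo $\lambda_3(\Phi)$. As $k\ge2$, we have $M_k\le P_3$, whence $\mathcal R\le\lambda_2(\Phi)$. Therefore $r_1,r_2,r_3$ are independent in $\mathcal R/\mathcal R^2[\mathcal R,\Phi]$. They do not span this space, because $\overline G$ is infinite. Thus
$$\dim H^2(Q_k,\F_2)\ge4,\qquad\dim H^1(Q_k,\F_2)=2.$$
Every presentation of $Q_k$ therefore has at least two generators, and at least two more relations than generators.

\smallskip
(c) The four elements $x_0^{\pm1},x_1^{\pm1}$ are distinct in the quotient $\Phi/\lambda_2(\Phi)$ of $Q_k$. Expansion follows from property (T) of $G$ \cite[Proposition 3.3.1]{Lu}, as in \cite{PV}. The inclusions $M_{k+1}\le M_k$ give the tower, and (a) gives its indices.
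\end{proof}

\section{Further remarks}

The argument for Theorem \ref{exp}(b) also applies to $w=h$. It shows that $\langle x_0,x_1\mid r_1,r_2,r_3,x_0^{2^m}\rangle$ is a finite $2$-group for every $m$. By contrast, $G_k$ is never a $2$-group. The ideal $\fa_k$ is found by one greatest common divisor computation, but we have no closed formula for it. The minimality in Theorem \ref{exp}(b) concerns the groups $Q_k$ only, and not arbitrary families of expanders.

Theorem \ref{csp} is not the whole of Serre's conjecture over function fields. We do not treat quaternion algebras, outer forms, or places $v$ at which $D$ is not split. The method does not apply to number fields, since it depends on moving the leg and on the sections $y_\Lambda$.

\section{Appendix}

Here we prove Proposition \ref{count}. The first step is to cut out the basic locus by Hasse invariants.

\begin{lemma}\label{hasse}
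There are closed subschemes $S=S_0\supset\dots\supset S_e$ and integers $n_r>0$ such that $S_{r+1}$ is the zero scheme of a section of $\omega^{n_r}|_{S_r}$, and the support of $S_e$ is the basic locus.
\end{lemma}

\begin{proof}
Let $\widetilde S$ be the reduced scheme of points of $S$ together with a lattice $L'$ containing both $L$ and $\varphi L$ with codimension one. The map $\widetilde S\to S$ is proper and surjective. It is bijective over the nonbasic locus, where $L'=L+\varphi L$. Put $L_n=\varphi^nL$ and $L_n'=\varphi^nL'$, so that $L_n\subset L_n'\supset L_{n+1}$. The line bundles $\ell=L_0'/L_0$ and $\ell'=L_0'/L_1$ satisfy
$$L_n'/L_n\cong\ell^{\,q_v^n},\qquad L_n'/L_{n+1}\cong(\ell')^{q_v^n},\qquad\omega\cong(\ell'\otimes\ell^{-1})^d.$$
For $i,j\ge1$, let $\widetilde S_{i,j}$ be the reduced closed subscheme defined by
\begin{align*}
(A_i)&\qquad\pi L_n'\subset L_0\quad\text{for }0\le n<i,\\
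(B_j)&\qquad\pi L_0'\subset L_n\quad\text{for }1\le n\le j.
\end{align*}
Then $\widetilde S_{1,1}=\widetilde S$. Let $T_r\subset S$ be the union of the images of the $\widetilde S_{i,j}$ with $i+j=r+2$. These sets are closed and decreasing.

Above a basic point all the conditions hold. This is clear if $L=\varphi L$, and otherwise follows from Lemma \ref{basic}(a). At a nonbasic point, the sums $L_0+\dots+L_n$ increase strictly, so $L_{-j}+\dots+L_i$ contains $L_0$ with codimension $i+j$. Conditions $(A_i)$ and $(B_j)$ place this sum inside $\pi^{-1}L_0$, and hence force $i+j\le d$. Therefore $T_e$ is the basic locus.

On $\widetilde S_{i,j}$ we have
\begin{gather*}
\pi L_i'\subset L_1\subset L_0',\qquad\pi L_i\subset\pi L_{i-1}'\subset L_0,\\
\pi L_0'\subset L_j\subset L_j',\qquad\pi L_1\subset\pi L_1'\subset L_{j+1}.
\end{gather*}
So multiplication by $\pi$ induces maps
$$h_i\colon L_i'/L_i\to L_0'/L_0,\qquad h_j'\colon L_0'/L_1\to L_j'/L_{j+1}.$$
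They are sections of $\ell^{-(q_v^i-1)}$ and $(\ell')^{q_v^j-1}$. They vanish exactly where $(A_{i+1})$ and $(B_{j+1})$ hold, respectively. For sufficiently divisible $n>0$, the products
$$h_i^{\,dn/(q_v^i-1)}\,(h_j')^{dn/(q_v^j-1)}$$
thus define a section $f$ of $\omega^n$ on $\coprod_{i+j=r+2}\widetilde S_{i,j}$, whose zero set is the preimage of $T_{r+1}$.

For $r<e$, the proper map from this disjoint union onto $T_r$ is bijective over $T_r\setminus T_{r+1}$. So $f$ is constant on its fibres. If $\Spec O$ is an affine open subset of the reduced scheme $T_r$ on which $\omega$ is trivial, then $\Spec O[f]\to\Spec O$ is finite and bijective on $\Fb$-points. Hence $f^{p^a}\in O$ for large $a$, where $p$ is the characteristic. A further $p$-power extends canonically over any given nilpotent thickening of $T_r$. This constructs the schemes $S_r$, with supports $T_r$, by induction.
\end{proof}

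\begin{proof}[Proof of Proposition \ref{count}]
Let $Z_*$ be the open and closed subscheme of $S_e$ supported on $Z$. The scheme $S$ is Cohen--Macaulay of pure dimension $2e$, and $\dim Z\le e$. So the $e$ sections in Lemma \ref{hasse} form a regular sequence along $Z$, and $Z_*$ is projective and Cohen--Macaulay of pure dimension $e$. For $i=0,1$ put
$$\beta_i(\cF)=\sum_{a_0,\dots,a_{e-1}\ge0}h^i\big(Z_*,\cF\otimes\omega^{-a_0n_0-\dots-a_{e-1}n_{e-1}}\big).$$
Since $\omega|_{Z_*}$ is ample and $e\ge2$, Serre duality and Serre vanishing show that both sums are finite. We claim that
\begin{equation}\label{est}
\beta_0(\cF)-\beta_1(\cF)\le\rk_RH^0(\widehat Y,\cF)\le\beta_0(\cF).
\end{equation}

In short exact sequences of complexes of vector spaces in nonnegative degrees, $h^0$ and $h^1$ are subadditive and $h^0-h^1$ is superadditive. The same holds for a complete descending filtration, provided that $H^0$ and $H^1$ of the graded pieces are finite dimensional and almost all zero. Indeed, by successive approximation, a sufficiently deep step of the filtration has $H^0=H^1=0$.

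Fix a finite affine covering of $\widehat Y$. Let $\mathcal C$ be the \v Cech complex of $\cF$, and let $\mathcal C_r(\cF)$ be that of its restriction to the completion of $S_r$. The powers of the ideal of $S_{r+1}$ give a complete filtration of $\mathcal C_r(\cF)$, with graded pieces $\mathcal C_{r+1}(\cF\otimes\omega^{-an_r})$ for $a\ge0$. Descending induction on $r$ shows that $\mathcal C/s=\mathcal C_0(\cF)$ satisfies
$$h^0\le\beta_0,\qquad h^1\le\beta_1,\qquad h^0-h^1\ge\beta_0-\beta_1.$$

The complex $\mathcal C$ is $s$-adically complete and torsion free, and $H^i(\mathcal C)/s$ embeds in $H^i(\mathcal C/s)$. By successive approximation, $H^0(\mathcal C)$ and $H^1(\mathcal C)$ are finitely generated over $R$. The first is free. Now \eqref{est} follows from the exact sequence
$$0\to H^0(\mathcal C)/s\to H^0(\mathcal C/s)\to H^1(\mathcal C)[s]\to0$$
and the inequalities $\dim H^1(\mathcal C)[s]\le\dim H^1(\mathcal C)/s\le h^1(\mathcal C/s)$.

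We turn to (b). The group $H^1(Z_*,\cF\otimes\omega^j)$ vanishes for all but finitely many $j\in\mathbb Z$, so $\beta_1(\cF\otimes\omega^n)=O(n^{e-1})$. Moreover, $h^0(Z_*,\cF\otimes\omega^j)$ is zero for $j\ll0$ and asymptotic to $r\delta_0j^e/e!$ for $j\to\infty$, where $\delta_0>0$ is the degree of the component. Summation gives
$$\beta_0(\cF\otimes\omega^n)\sim\frac{r\delta_0\,n^{2e}}{(2e)!\,n_0\cdots n_{e-1}},$$
and (b) follows from \eqref{est}.

For (a), choose $b>0$ and a section of $\omega^b\otimes\cL^{-1}$ on $Z_*$ which vanishes at no associated point. It embeds $\cL^n|_{Z_*}$ in $\omega^{bn}|_{Z_*}$. Hence $\beta_0(\cF\otimes\cL^n)\le\beta_0(\cF\otimes\omega^{bn})=O(n^{2e})$, and \eqref{est} applies again.
\end{proof}

\end{document}
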